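\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\arabic*)}}
\numberwithin{equation}{section}

\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\poly}{poly}
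\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Near}{Near}
\DeclareMathOperator{\supp}{supp}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Denoise}{\textnormal{\textsc{Denoise}}}
\newcommand{\Fit}{\textnormal{\textsc{Fit}}}

\title{Mixtures of Gaussians Can Be Robustly Learned\\ with Optimal Error at Every Corruption Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of learning a mixture of $k$ Gaussians in $\R^d$, with arbitrary weights, means and covariances, when an $\eps$-fraction of the data is adversarial. For $\eps<1/2$, no estimator can guarantee total variation error below $\eps$. The error bounds of the known efficient algorithms deteriorate with $k$, and are vacuous unless $\eps$ is below a threshold that depends on $k$.

We give an algorithm with error $\eps+\eta$ that runs in time $d^{\poly(k/\eta)}$, for all $k$, $\eps$ and $\eta$. It yields agnostic learning of Gaussian mixtures to error $2\,\OPT+\eta$, and proper agnostic learning to error $3\,\OPT+\eta$. When the weights are at least $w$, it achieves error $(1+\eta)\eps$ in quasi-polynomial time $d^{\poly(1/w,\,1/\eta,\,\log(1/\eps))}$. Without a bound on the weights, we show that statistical query algorithms need an exponent polynomial in $1/\eps$, even for $k=\log^3(1/\eps)$ and error $\eps^{0.01}$.

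The algorithm applies to the corrupted distribution an operator that nearly fixes the mixture and has norm close to $1$ in total variation. The key to computing this operator is a dimension-free fact about sum-of-squares: a pseudo-density of moderate $L^2$ norm becomes almost nonnegative after a little Gaussian noise.
\end{abstract}

\tableofcontents

\section{Introduction}

A robust estimator should recover a distribution from samples of which an $\eps$-fraction have been replaced by an adversary. If running time is ignored, this problem has a clean answer. For any class of bounded statistical complexity, the minimum distance estimator of Yatracos~\cite{Yat85} has total variation error $2\eps+o(1)$. Bousquet, Kane and Moran~\cite{BKM19} showed that, for finite classes, an estimator that may leave the class achieves $\eps+o(1)$. The class affects the number of samples, but it does not affect the dependence of the error on $\eps$.

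These estimators take exponential time in high dimensions. The first efficient robust estimators are due to~\cite{DKK16,LRV16}, and the algorithm of~\cite{DKK16} learns a single Gaussian to error $\tilde O(\eps)$. Kothari, Manohar and Zhang~\cite{KMZ22}, whose paper is the starting point of this one, asked whether a general-purpose method can be as accurate. They showed that the canonical sum-of-squares relaxation also achieves $\tilde O(\eps)$. Both analyses use algebraic relations between the moments of one Gaussian. Error $O(\eps)$ is known in quasi-polynomial time when the covariance is given~\cite{DKS17}, or when the adversary can only add points~\cite{DKK18}.

\paragraph{Robust learning of mixtures.} For mixtures of $k$ Gaussians, the gap between efficient and inefficient estimators is much wider. Liu and Moitra~\cite{LM21}, under assumptions on the mixture, and Bakshi, Diakonikolas, Jia, Kane, Kothari and Vempala~\cite{BDJ22}, in general, obtain error $O_k(\eps^{c_k})$ for a small $c_k>0$. Liu and Moitra~\cite{LM22} improved this to $\eps\log^{O_k(1)}(1/\eps)$ when the weights are bounded below and the variances are bounded above and below. These bounds require $\eps$ to be small in terms of $k$. They say nothing about, say, a thousand components and one percent of outliers, where the adversary can delete whole components and invent new ones. Error $O(\eps)$ with a constant independent of $k$ is known in one dimension~\cite{CDSS14}, and in time exponential in $d$~\cite{ABH20}. This leads to the question of this work:

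\emph{Can a mixture of Gaussians be learned, in time polynomial in the dimension, as accurately as by the best inefficient estimator? Can even a fixed fraction of outliers be tolerated for all $k$?}

We answer both parts positively, with the optimal leading constant.

\subsection{Our results}

Let $d\ge2$ and $B\ge1$. Let $\cG_B$ be the set of Gaussians $\cN(\mu,\Sigma)$ on $\R^d$ with $|\mu|\le2^B$ and $2^{-B}I\preceq\Sigma\preceq2^BI$. A \emph{$k$-mixture} is a convex combination of $k$ members of $\cG_B$. Our running times are polynomial in $B$, so exponentially large condition numbers are allowed.

\begin{definition}[Contamination models]
In the \emph{agnostic model}, the input is an i.i.d.\ sample from an arbitrary distribution $P$, and $\OPT$ is the infimum of $\tv(P,M)$ over $k$-mixtures $M$. In the \emph{strong contamination model}, an adversary inspects an i.i.d.\ sample from $M$ and replaces at most an $\eps$-fraction of its points.
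\end{definition}

The algorithm maintains a short list $\cA$ of Gaussians, which we call \emph{anchors}, and uses two subroutines. $\Denoise$ (Proposition~\ref{prop:denoise}) estimates a density, and is accurate for all mixtures whose components lie within distance $R$ of the anchors. $\Fit$ (Lemma~\ref{lem:fit}) finds the Gaussian, or the mixture, near the anchors that best overlaps a given function.

\begin{mdframed}
\begin{algorithm}[Robust density estimation]\label{alg:main}
\mbox{}
\begin{description}
\item[Input:] Samples from $P$, the bound $B$, and parameters $\alpha,\eta,\delta\in(0,1/2)$.
\item[Operation:] Set $s=\lceil4/\alpha\rceil$, $\beta=\alpha/(8s)$ and $R=4\beta^{-4}$. Set $t_i=2^{-B}\big((1+\beta/\sqrt d)^{J-i}-1\big)$, where $J$ is the least integer with $t_0\ge4^{B+1}d$. Start with $\cA=\{\cN(0,t_0I)\}$. For $i=1,\dots,J$:
\begin{enumerate}
\item $H\leftarrow\Denoise\big(P*\cN(0,t_iI),\cA,R,\alpha/8,\alpha/8\big)$.
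\item For $j=1,\dots,s$: $A_j'\leftarrow\Fit(H,\cA,R,1,\alpha/4)$, and then $H\leftarrow(H-A_j')_+$.
\item $\cA\leftarrow\{A_1',\dots,A_s'\}$.
\end{enumerate}
\item[Output:] The function $\Denoise(P,\cA,R,\eta,\delta)$, normalized to a probability density.
\end{description}
\end{algorithm}
\end{mdframed}

\begin{mtheorem}[Optimal error for all mixtures]\label{thm:main}
Let $k\ge1$ and $\eta\in(0,1)$. There is an algorithm that takes samples from an arbitrary distribution $P$ on $\R^d$, runs in time $\poly(B)\cdot d^{\poly(k/\eta)}$, and outputs a probability density $\hat H$ and a mixture $\hat M$ of $k$ Gaussians. With probability at least $0.99$, every $k$-mixture $M$ satisfies
\begin{enumerate}
\item (Density estimation) $\tv(\hat H,M)\le\tv(P,M)+\eta$, and
\item (Proper learning) $\tv(\hat M,M)\le2\,\tv(P,M)+\eta$.
\end{enumerate}
\end{mtheorem}

The algorithm is not told the corruption rate. The constant $1$ in (1) is optimal already for $k=1$. Indeed, the average of two Gaussians at distance $2\eps<1$ is $\eps$-close to both, and no density is closer than $\eps$ to both. Even without corruptions, Theorem~\ref{thm:main} extends the algorithm of Chen, Kontonis and Shah~\cite{CKS25}, whose running time has the same form but which is improper and needs well-conditioned mixtures.

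\begin{remark}[Computational model]
We count operations on real numbers, including $\exp$, $\log$, eigendecompositions and Gaussian sampling, and do not analyze rounding errors. The running time also bounds the number of samples. Within the same time one can sample from $\hat H$, and evaluate it up to its normalizing constant, which can be estimated. The algorithm uses $P$ only through expectations of bounded functions, so it is a statistical query (SQ) algorithm.
\end{remark}

For small $\eps$, Theorem~\ref{thm:main} needs time $d^{\poly(k/\eps)}$ to reach error $O(\eps)$. The dependence on $\eps$ improves exponentially when no component is very light, for instance when the weights are equal.

\begin{mtheorem}[Optimal error in quasi-polynomial time]\label{thm:quasi}
Let $w\in(0,1]$ and $\eta,\delta\in(0,1/2)$. There is an algorithm that takes samples from an arbitrary distribution $P$, runs in time $\poly(B)\cdot d^{\poly(1/w,\,1/\eta,\,\log(1/\delta))}$, and outputs a probability density $\hat H$. With probability at least $0.99$, every mixture $M$ of members of $\cG_B$ with weights at least $w$ satisfies
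\[
\tv(\hat H,M)\le(1+\eta)\,\tv(P,M)+\delta .
\]
\end{mtheorem}

\begin{corollary}[Agnostic learning and strong contamination]\label{cor:main}
In the agnostic model, the outputs of Theorem~\ref{thm:main} satisfy $\tv(\hat H,P)\le2\,\OPT+\eta$ and $\tv(\hat M,P)\le3\,\OPT+\eta$. In the strong contamination model, Theorems~\ref{thm:main} and~\ref{thm:quasi} hold for the true mixture $M$ with probability at least $0.9$, with $\eps$ in place of $\tv(P,M)$.
\end{corollary}

By~\cite{DKS17}, SQ algorithms need $d^{\Omega(k)}$ time even without corruptions, and $d^{\log^{\Omega(1)}(1/\eps)}$ time to reach error $O(\eps)$ even for one Gaussian. So quasi-polynomial time is the right target in Theorem~\ref{thm:quasi}. One might hope for time $d^{\poly(k,\log(1/\eps))}$ with no condition on the weights. We show that this is impossible for SQ algorithms, even if the adversary can only add points and the error may be far larger than $\eps$.

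\begin{mtheorem}[A polynomial exponent is necessary]\label{thm:lower}
Fix $c\in(0,1)$. Let $\eps$ be sufficiently small, let $k=\lceil\log^3(1/\eps)\rceil$ and $B=O(\log(1/\eps))$, and let $d$ be sufficiently large in terms of $\eps$. Suppose that an SQ algorithm, given any distribution $(1-\eps)M+\eps N$ with $M$ a $k$-mixture, learns $M$ to total variation error $\eps^c$. Then it makes $2^{d^{\Omega(1)}}$ queries, or a query of tolerance $d^{-\Omega(\eps^{-c/16})}$.
\end{mtheorem}

We have not optimized the polynomials in the exponents. For fixed $k$ and $\eps\to0$, the algorithms of~\cite{BDJ22,LM22} are faster than ours, at the price of larger error. We do not know whether the factor $2$ in Theorem~\ref{thm:main}(2) is necessary.

\subsection{A brief overview of our key ideas}

Earlier algorithms estimate moments and convert the moment error to total variation. The conversion costs a factor that grows with $k$. We instead look for a linear operator $T$ on measures with $TM\approx M$ and with norm at most $1+\eta$ in total variation. Then $TP-M\approx T(P-M)$, so $TP$ is essentially as close to $M$ as $P$ is. The work lies in making $TP$ computable from samples.

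\paragraph{Densities that are polynomials.} Suppose first that $M=p\gamma$, where $\gamma$ is the standard Gaussian and $p$ has low degree. A suitable signed combination of Gaussian noise operators fixes $p$, has norm $1+\eta$, and suppresses high degrees. It would therefore seem enough to know the low-degree Hermite coefficients of $P$. But discarding the high degrees is not a contraction, and outliers can have Hermite coefficients that grow with $d$.

\paragraph{Enter pseudo-densities.} A simple filter bounds the $L^2$ norm of the low-degree part of the outliers, independently of $d$. That low-degree part is a pseudo-density: it is nonnegative on squares. We prove that every bounded nonnegative function, after noise, is close to the square of a polynomial whose degree does not depend on $d$ (Theorem~\ref{thm:pos}). By duality, the noisy pseudo-density is almost nonnegative. Its $L^1$ norm is then almost its mass, which is what we need.

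\paragraph{Gluing different scales.} Components with very different covariances cannot be written as polynomial multiples of one Gaussian. Given the anchors, we cut space into smooth cells on which their log-likelihood ratios have fixed orders of magnitude. To each cell we attach a weighted geometric mean of the anchors. Every Gaussian near an anchor is then close to a low-degree polynomial multiple of this mean, on every cell. Polynomial multiples of Gaussians were used as hypotheses in~\cite{LM22}, and piecewise polynomials in~\cite{CDSS14,CKS25}.

\paragraph{Finding the anchors.} We add so much noise to the data that all components look alike, and then remove it slowly. At each noise level, the old anchors give a density estimate and the estimate gives new anchors. Gatmiry, Kelner and Lee~\cite{GKL24} maintain warm starts in this way for mixtures with identity covariance. Finding anchors is a list-decoding problem, first solved by Ivkov and Kothari~\cite{IK22} using sum-of-squares. Our route is short given the other tools, and gives a list of size $O(1/\alpha)$ with polynomial accuracy, which the exponents in our theorems require.

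\section{Preliminaries}\label{sec:prelim}

We identify measures with their densities when these exist, and write $\|\sigma\|$ for the total variation norm of a signed measure. We write $\gamma=\cN(0,I)$. Unless stated otherwise, $\E$ and $\|f\|_p$ refer to $\gamma$. For vectors, matrices and tensors, $|\cdot|$ is the Euclidean (Frobenius) norm. A \emph{quadratic} is a polynomial of degree at most $2$. The letter $C$ denotes a large absolute constant that may change between uses.

Our subroutines are randomized. Their failure probability can be made $\xi$ at a cost of a factor $\poly\log(1/\xi)$, so we assume throughout that all calls succeed. The lemmas of this section are proved in Appendix~\ref{app:prelim}.

\subsection{Overlap and nearby Gaussians}

The \emph{overlap} of two finite nonnegative measures is
\begin{equation}\label{eq:ov}
\ov(P,Q)=\|P\wedge Q\|=\tfrac12\big(\|P\|+\|Q\|-\|P-Q\|\big)=\min_{0\le f\le1}\Big(\int(1-f)\,dP+\int f\,dQ\Big).
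\end{equation}
For probability measures it equals $1-\tv(P,Q)$. It is monotone and subadditive in each argument. It does not decrease when both arguments are convolved with the same probability measure.

\begin{definition}
Let $A$ be a nondegenerate Gaussian and $R\ge1$. Choose affine coordinates in which $A=\gamma$. Then $\Near_R(A)$ is the set of Gaussians $\cN(\mu,\Sigma)$ with $|\mu|\le R$, $|\Sigma-I|\le R$ and $\Sigma\succeq I/R$. For a list $\cA$, let $\Near_R(\cA)=\bigcup_{A\in\cA}\Near_R(A)$.
\end{definition}

We write $\sd_A(q)$ for the standard deviation of $q$ under $A$.

\begin{lemma}\label{lem:near}
Let $A$ and $G$ be nondegenerate Gaussians.
\begin{enumerate}
\item If $\ov(A,G)\ge\beta$, then $G\in\Near_R(A)$ for $R=4\beta^{-4}$.
\item If $G\in\Near_R(A)$, then $\KL(G\|A)\le R^3$ and $\KL(A\|G)\le R^3$. Also, if $\Sigma\succeq I$, then $2\KL(\cN(\mu,\Sigma)\|\gamma)\le|\mu|^2+|\Sigma-I|^2$.
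\item Let $\kappa=1+\KL(A\|G)$. Then $\sd_A(\log(G/A))\le C\kappa$, and $\sd_A(q)\le C\kappa\sd_G(q)$ for every quadratic $q$.
\end{enumerate}
\end{lemma}

\begin{fact}[Concentration, and anti-concentration~\cite{CW01}]\label{fact:quad}
Let $q$ be a quadratic and $\xi\in(0,1)$. Each of the events $|q-\E q|>C\sd_\gamma(q)\log(2/\xi)$ and $|q|<\xi^2\|q\|_2/C$ has $\gamma$-probability at most $\xi$.
\end{fact}

\subsection{Noise operators and polynomial approximation}

Let $f=\sum_jf^{=j}$ be the Hermite expansion of $f$, and define $f^{\le m}$ and $f^{>m}$ accordingly. The noise operator is $U_zf=\sum_jz^jf^{=j}$. For $\rho\in[0,1]$ we have $U_\rho f(x)=\E_yf(\rho x+\sqrt{1-\rho^2}\,y)$, so $U_\rho$ is self-adjoint and is a contraction on every $L^p(\gamma)$.

Given an integer $n\ge1$, a point $x$ and a radius $r>0$, we measure smoothness by
\[
[f]_r=\sum_{i=0}^n\frac{r^i}{i!}\,|\nabla^if(x)| .
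\]

\begin{lemma}[Derivatives and Hermite tails]\label{lem:calc}
\mbox{}
\begin{enumerate}
\item If $|f|\le1$ and $c>0$, then $|\nabla^i(f*\cN(0,cI))|\le\sqrt{i!}\,c^{-i/2}$ everywhere.
\item $[f+g]_r\le[f]_r+[g]_r$ and $[fg]_r\le[f]_r[g]_r$. If $\varphi$ is univariate and $|\varphi^{(i)}(f(x))|/i!\le c_i$ for $0\le i\le n$, then $[\varphi\circ f]_r\le\sum_{i\le n}c_i\big([f]_r-|f(x)|\big)^i$.
\item Let $f\in C^n$ have derivatives of polynomial growth, and suppose $\big\||\nabla^nf|\big\|_2\le KL^n$. Then $\|f^{>m}\|_2\le K8^{-n}$ for all $m\ge n+64L^2$.
\end{enumerate}
\end{lemma}

We also need approximation in $L^4$, where truncating the Hermite expansion does not work. The next lemma is the Gaussian form of a heat-smoothing estimate from~\cite{MN14,EI20}.

\begin{lemma}\label{lem:lens}
Let $g\in L^4(\gamma)$, $\rho\in(0,1)$ and $D\ge1$. There is a polynomial $q$ of degree less than $D$ with $\|U_\rho g-q\|_4\le e^{-(1-\rho)^2D/2}\|g\|_4$.
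\end{lemma}

\section{Learning Mixtures with Optimal Error}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:quasi} from three lemmas. The lemmas are proved in Sections~\ref{sec:generic}, \ref{sec:partition} and~\ref{sec:fit}.

\subsection{Density estimation given anchors}

The first lemma handles densities that are polynomial multiples of one Gaussian.

\begin{lemma}[Generic estimation lemma]\label{lem:generic}
Let $m\ge1$, $\eta\in(0,1)$ and $\Lambda\ge2$. Let $Q=\psi P$, where we can sample from $P$ and evaluate $\psi\colon\R^d\to[0,1]$. In time $d^{\poly(m,1/\eta,\log\Lambda)}$ one can compute a function $h$ with $|h|\le\poly(\Lambda)$ and $\big|\E h-\|Q\|\big|\le1/\Lambda$, such that
\[
\|h-p\|_1\le(1+\eta)\,\|Q-p\gamma\|+1/\Lambda
\]
for every polynomial $p$ of degree at most $m$ with $\|p\|_2\le\Lambda$.
\end{lemma}

The second lemma reduces the general case to this one.

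\begin{lemma}[Partition of unity]\label{lem:partition}
Let $\cA$ be a list of $s$ Gaussians, $R\ge1$ and $\delta\in(0,1/2)$. For some $L=\poly(s,R,\log(1/\delta))$, one can construct at most $2^L$ pairs $(\psi_a,\gamma_a)$, where $\gamma_a$ is a Gaussian, $\psi_a\ge0$ and $\sum_a\psi_a=1$, with the following property. For every $G\in\Near_R(\cA)$ there are polynomials $p_a$ of degree at most $L$ with
\[
\|p_a\|_{L^2(\gamma_a)}\le2^L\qquad\text{and}\qquad\sum_a\|\psi_aG-p_a\gamma_a\|\le\delta .
\]
The construction, and each evaluation of $\psi_a$, takes time $2^L\poly(d)$.
\end{lemma}

\begin{proposition}\label{prop:denoise}
There is a subroutine $\Denoise(P,\cA,R,\eta,\delta)$ that runs in time $d^{\poly(|\cA|,R,1/\eta,\log(1/\delta))}$ and outputs an evaluable function $H\ge0$ with $1-\delta\le\|H\|\le1$. For every nonnegative combination $F$ of members of $\Near_R(\cA)$ with $\|F\|\le1$,
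\[
\|H-F\|\le(1+\eta)\|P-F\|+\delta\qquad\text{and}\qquad\ov(H,F)\ge\ov(P,F)-\eta-\delta .
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:partition} with accuracy $\delta_1=\delta/6$. For each $a$, apply Lemma~\ref{lem:generic} to $\psi_aP$, in coordinates where $\gamma_a=\gamma$, with $m=L$ and $\Lambda=2^L/\delta_1$. Call the result $h_a$, and put $H_0=\sum_ah_a\gamma_a$. Then $|\int H_0-1|\le\delta_1$.

By linearity, the conclusion of Lemma~\ref{lem:partition} holds for $F$ in place of $G$. Since $\sum_a\|\psi_a(P-F)\|=\|P-F\|$,
\[
\|H_0-F\|\le\sum_a\|(h_a-p_a)\gamma_a\|+\delta_1\le(1+\eta)\sum_a\|\psi_aP-p_a\gamma_a\|+2\delta_1\le(1+\eta)\|P-F\|+4\delta_1 .
\]
Let $z=\|(H_0)_-\|$ and $Z=\|(H_0)_+\|$. As $F\ge0$, passing to $(H_0)_+$ decreases the distance to $F$ by exactly $z$. Dividing by $Z$ then increases it by at most $|Z-1|\le z+\delta_1$.

We have $Z\ge1/2$ and $(H_0)_+\le\poly(\Lambda)\sum_a\gamma_a$. So we can sample from $(H_0)_+/Z$ by rejection, and find $\hat Z\in[Z,(1+\delta_1)Z]$ by importance sampling. The function $H=(H_0)_+/\hat Z$ satisfies the first inequality. The second follows from~\eqref{eq:ov} and $\|P-F\|\le2$.
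\end{proof}

\subsection{Finding anchors}

The third lemma fits Gaussians to a function that we can evaluate.

\begin{lemma}[Fitting]\label{lem:fit}
Let $H\ge0$ be integrable. There is a subroutine $\Fit(H,\cA,R,k,\zeta)$ that uses $\poly(d)\,|\cA|^{O(k)}\,2^{\poly(kR/\zeta)}$ time and evaluations of $H$, and outputs a mixture $\hat M$ of $k$ Gaussians. It satisfies $\ov(H,\hat M)\ge\ov(H,M)-\zeta$ for every mixture $M$ of $k$ members of $\Near_R(\cA)$.
\end{lemma}

Call $G\in\cG_B$ \emph{visible} if $\ov(P,G)\ge\alpha$.

\begin{proposition}\label{prop:anchors}
The loop of Algorithm~\ref{alg:main} takes time $\poly(B)\,d^{\poly(1/\alpha)}$. At its end, every visible $G$ has overlap at least $2\beta=\Omega(\alpha^2)$ with some anchor. In particular, $G\in\Near_R(\cA)$.
\end{proposition}

\begin{proof}
The time bound holds because $J=O(\sqrt d\,(B+\log d)/\beta)$. Fix a visible $G$. Write $G_i=G*\cN(0,t_iI)$ and $P_i=P*\cN(0,t_iI)$, so that $\ov(P_i,G_i)\ge\alpha$ for all $i$. We show by induction that, after round $i$, some anchor has overlap at least $2\beta$ with $G_i$. This suffices, since $t_J=0$.

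By Lemma~\ref{lem:near}(2), $\KL(G_0\|\cN(0,t_0I))\le1/4$. By Pinsker's inequality the overlap is at least $1/2$, which settles $i=0$.

Let $i\ge1$. Relative to the covariance of $G_i$, the covariance of $G_{i-1}$ has eigenvalues in $[1,1+\beta/\sqrt d]$. The same two bounds give $\tv(G_{i-1},G_i)\le\beta$. So $G_i$ has overlap at least $\beta$ with an old anchor, and $G_i\in\Near_R(\cA)$ by Lemma~\ref{lem:near}(1). By Proposition~\ref{prop:denoise}, the function $H$ from step (1) satisfies $\ov(H,G_i)\ge3\alpha/4$.

Let $H_j$ be the function given to the $j$th call of $\Fit$. The subsequent update removes mass $\ov(H_j,A_j')$, and $\|H\|\le1$. Hence $\ov(H_j,A_j')\le1/s\le\alpha/4$ for some $j$. For this $j$, Lemma~\ref{lem:fit} gives $\ov(H_j,G_i)\le\alpha/2$. Since $H\le H_j+\sum_{l<j}A_l'$, subadditivity gives $\sum_l\ov(A_l',G_i)\ge\alpha/4$. One of the terms is at least $\alpha/(4s)=2\beta$.
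\end{proof}

\subsection{Analyzing the algorithm: proofs of Theorems~\ref{thm:main} and~\ref{thm:quasi}}

Let $H$ be the result of the last call of $\Denoise$, and let $\hat H=H/\|H\|\ge H$. Let $M$ be a mixture of members of $\cG_B$, and put $\eps=\tv(P,M)$. Write $M=F+F'$, where $F$ collects the visible components and $F'$ collects the others, of which there are $k'$. By Proposition~\ref{prop:anchors}, the guarantee of Proposition~\ref{prop:denoise} applies to $F$. By subadditivity,
\begin{equation}\label{eq:visible}
\ov(P,F)\ge1-\eps-\alpha k' .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\xi=\eta/8$, and run Algorithm~\ref{alg:main} with parameters $(\xi/k,\xi,\xi)$. By Proposition~\ref{prop:denoise} and~\eqref{eq:visible},
\[
\ov(\hat H,M)\ge\ov(H,F)\ge1-\eps-3\xi .
\]
This proves (1). Let $\hat M=\Fit(H,\cA,R,k,\xi)$. Replacing each invisible component of $M$ by an anchor gives a mixture of $k$ members of $\Near_R(\cA)$ that dominates $F$. Hence $\ov(\hat H,\hat M)\ge\ov(H,F)-\xi\ge1-\eps-4\xi$. The triangle inequality through $\hat H$ gives $\tv(\hat M,M)\le2\eps+7\xi$.
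\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Run Algorithm~\ref{alg:main} with parameters $(\alpha,\eta/3,\delta)$, where $\alpha=\eta w^2/6$. By~\eqref{eq:ov} and~\eqref{eq:visible}, $\|P-F\|+\|F'\|\le2(\eps+\alpha k')$. Therefore
\[
\|\hat H-M\|\le\delta+\|H-F\|+\|F'\|\le2(1+\eta/3)(\eps+\alpha k')+2\delta .
\]
If $k'=0$ we are done. Otherwise, an invisible component $G$ satisfies $\alpha>\ov(P,G)\ge\ov(M,G)-\eps\ge w-\eps$, so $\eps\ge w/2$. Since $k'\le1/w$, we get $\alpha k'\le\eta\eps/3$. Finally, $(1+\eta/3)^2\le1+\eta$.
\end{proof}

\section{A Generic Estimation Lemma}\label{sec:generic}

\subsection{Noise makes pseudo-densities nonnegative}

A \emph{degree-$D$ pseudo-density} is a polynomial $u$ of degree at most $D$ such that $\E[uq^2]\ge0$ for every polynomial $q$ of degree at most $D/2$. We do not require $\E u=1$.

\begin{theorem}\label{thm:pos}
Let $\zeta,\tau\in(0,1)$, let $j\ge1$ be an integer, and let $D\ge Cj^5/(\zeta^4\tau^2)$. For every degree-$D$ pseudo-density $u$ and every $\rho\in[0,1-\tau]$,
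\[
\E\,(U_\rho u)_-\le\zeta\,\E u+2^{-j}\|u\|_2 .
\]
\end{theorem}

\begin{proof}
Let $f=\one(U_\rho u<0)$ and $g=\sqrt{U_\rho f+\zeta}$, so that $|g|\le\sqrt2$. Put $n=j+4$. We will find a polynomial $q$ of degree at most $D/2$ with $\|g-q\|_4\le4\cdot2^{-n}$. Given $q$, self-adjointness of $U_\rho$ and the inequality $\E[uq^2]\ge0$ give
\[
\E(U_\rho u)_-=\zeta\,\E u-\E[ug^2]\le\zeta\,\E u+\|u\|_2\,\|q-g\|_4\,\|q+g\|_4\le\zeta\,\E u+2^{-j}\|u\|_2 .
\]

\emph{Approximation in $L^2$.} Since $1-\rho^2\ge\tau$, Lemma~\ref{lem:calc}(1) gives $|\nabla^iU_\rho f|/i!\le\tau^{-i/2}$. Let $r=\zeta\sqrt\tau/3$. At every point,
\[
[U_\rho f]_r-|U_\rho f|\le\sum_{i\ge1}(\zeta/3)^i\le\zeta/2 .
\]
The $i$th Taylor coefficient of the square root at a point of $[\zeta,2]$ has absolute value at most $\sqrt2\,\zeta^{-i}$. By Lemma~\ref{lem:calc}(2), $[g]_r\le3$, and so $|\nabla^ng|\le3(n/r)^n$. By Lemma~\ref{lem:calc}(3),
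\[
\|g^{>m}\|_2\le3\cdot8^{-n}\qquad\text{for }m=\lceil n+64n^2/r^2\rceil .
\]

\emph{From $L^2$ to $L^4$.} Let $W=U_{1-1/(8m)}$, and write
\[
g=g_0+Wg_1,\qquad g_0=(I-W)^ng,\qquad g_1=\sum_{i<n}(I-W)^ig .
\]
Both $g_0$ and $g_1$ are bounded by $\sqrt2\cdot2^n$. The eigenvalues of $I-W$ lie in $[0,1]$, and in $[0,1/8]$ on degrees up to $m$. So $\|g_0\|_2\le5\cdot8^{-n}$, and
\[
\|g_0\|_4\le\big(\|g_0\|_2\|g_0\|_\infty\big)^{1/2}\le3\cdot2^{-n}.
\]
By Lemma~\ref{lem:lens}, some $q$ of degree less than $256nm^2$ has $\|Wg_1-q\|_4\le e^{-2n}\sqrt2\cdot2^n\le2^{-n}$. This degree is at most $D/2$.
\end{proof}

\subsection{Filtering and smoothing: proof of Lemma~\ref{lem:generic}}

Set $\zeta=\eta/8$, $\tau=1/\lceil4m^2/\zeta\rceil$, $K=C\Lambda^4$ and $j=\lceil2\log_2K\rceil$. Let $D$ be as in Theorem~\ref{thm:pos}. Then $D\ge m$ and $(1-\tau)^D\le K^{-2}$. Let $\Phi(x)\in\R^N$, with $N\le(d+1)^D$, list the orthonormal Hermite polynomials of degree at most $D$. For a signed measure $\sigma$ put $\Pi\sigma=\langle\int\Phi\,d\sigma,\Phi\rangle$. Then $\E[q\,\Pi\sigma]=\int q\,d\sigma$ whenever $\deg q\le D$. In particular, $\Pi\sigma$ is a pseudo-density if $\sigma\ge0$, and $\Pi(b\gamma)=b^{\le D}$.

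\paragraph{The smoothing operator.} Let $S=\{0,\tau,2\tau,\dots,1-\tau\}$. By Markov's inequality for polynomials, a univariate $q$ of degree at most $m$ has $\max_{[0,1]}|q'|\le2m^2\max_{[0,1]}|q|$. Hence
\[
|q(1)|\le\max_{[0,1]}|q|\le(1-2m^2\tau)^{-1}\max_S|q|\le(1+\zeta)\max_S|q| .
\]
By linear programming duality, we can find $(c_\rho)_{\rho\in S}$ with $\sum_\rho|c_\rho|\le1+\zeta$ and $\sum_\rho c_\rho\rho^i=1$ for $0\le i\le m$. The operator $V=\sum_\rho c_\rho U_\rho$ preserves means and fixes all polynomials of degree at most $m$.

\paragraph{The filter.} We construct $\phi\colon\R^d\to[0,1]$ with
\begin{equation}\label{eq:filter}
\E(1-\phi)\le2/K\qquad\text{and}\qquad\|\Pi(\phi Q)\|_2\le K+2 .
\end{equation}
The procedure is a variant of the polynomial filters in~\cite{DKS18,GSSV24}. Let $L=\sqrt{NK}$, and start with $\phi=\one(|\Phi|\le L)$. This removes $\gamma$-mass at most $1/K$. In each round, use fresh samples to compute a vector $v$ within $1/K$ of $\int\phi\Phi\,dQ$. If $|v|\le K+1$, stop. Otherwise, $q=\langle v/|v|,\Phi\rangle$ satisfies $\|q\|_2=1$ and $\int\phi q\,dQ\ge K$, and $|q|\le L$ wherever $\phi>0$. Replace $\phi$ by $\phi\cdot(1-|q|/L)$.

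An update decreases $\int\phi\,dQ$ by at least $K/L$, and decreases $\E\phi$ by at most $1/L$. So there are at most $L/K$ updates, and~\eqref{eq:filter} holds at the end.

\paragraph{The estimate.} Define a linear map from signed measures to polynomials by
\[
T\sigma=V\Pi(\phi\sigma)+\int(1-\phi)\,d\sigma .
\]
Then $\E[TQ]=\|Q\|$ and $\|TQ\|_2=O(K)$. The last vector $v$ and one more empirical mean determine $TQ$ up to $O(1/K)$ in $L^2$. Let $h$ be this estimate, clipped to $[-K^3,K^3]$. Clipping changes it by $O(K^2/K^3)$ in $L^1$, so $\|h-TQ\|_1=O(1/K)$. It remains to compare $TQ$ with $p$.

First, $T$ nearly fixes $p\gamma$. The function $b=(1-\phi)p$ has $\|b\|_2\le\Lambda$ and $\|b\|_1\le\Lambda\sqrt{2/K}$. Since $T(p\gamma)-p=\E b-Vb+Vb^{>D}$,
\begin{equation}\label{eq:fix}
\|T(p\gamma)-p\|_1\le3\|b\|_1+2(1-\tau)^D\Lambda=O(\Lambda/\sqrt K).
\end{equation}

Second, $T$ nearly contracts every $\sigma\ge0$ with $\|\Pi(\phi\sigma)\|_2\le3K$. For each $\rho\in S$, Theorem~\ref{thm:pos} and the identity $\|f\|_1=\E f+2\E f_-$ give $\|U_\rho\Pi(\phi\sigma)\|_1\le(1+2\zeta)\|\phi\sigma\|+6/K$. As $(1+\zeta)(1+2\zeta)\le1+\eta$,
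\begin{equation}\label{eq:contract}
\|T\sigma\|_1\le(1+\eta)\|\sigma\|+12/K .
\end{equation}

Let $Q-p\gamma=\sigma_+-\sigma_-$ be the Jordan decomposition. Since $Q\ge0$, we have $\sigma_-\le|p|\gamma$, and so $\|\Pi(\phi\sigma_-)\|_2\le\Lambda$. By~\eqref{eq:filter}, $\|\Pi(\phi\sigma_+)\|_2\le K+2+2\Lambda\le3K$. Thus~\eqref{eq:contract} applies to both parts. Together with~\eqref{eq:fix}, it gives
\[
\|h-p\|_1\le(1+\eta)\|Q-p\gamma\|+O(\Lambda/\sqrt K).
\]
The last term is at most $1/\Lambda$ by the choice of $K$. \qed

\section{A Partition of Unity: Proof of Lemma~\ref{lem:partition}}\label{sec:partition}

Let $\cA=\{A_1,\dots,A_s\}$. Put $\nu=\max_jA_j$ and $\ell_{ij}=\log(A_i/A_j)$, which is a quadratic. We will choose an integer $n$ at the end. In this section, $L$ denotes quantities of size $\poly(s,R,\log(1/\delta))$ that do not depend on $n$ and may change between uses.

Let $\lambda=CR^3\log(2s/\delta)$. For $G\in\Near_R(A_l)$, define
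\[
X_G=\{x:\ e^{-\lambda}\nu(x)\le G(x)\le e^{\lambda}A_l(x)\}.
\]
Under $G$, the first inequality fails with probability at most $se^{-\lambda}$, by Markov's inequality. The quadratic $\log(G/A_l)$ has mean and standard deviation $O(R^3)$ under $G$, by Lemma~\ref{lem:near}. So Fact~\ref{fact:quad} gives $G(X_G)\ge1-\delta/4$.

\subsection{The cells and their Gaussians}

Let $\chi$ be the distribution function of a sum of $n+1$ independent uniform variables on $[0,1/(n+1)]$. It is nondecreasing and $C^n$, equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and satisfies $|\chi^{(i)}|\le(4n)^i$ for $i\le n$.

We first select a dominant anchor. Let
\[
\omega_i=\prod_{j\ne i}\chi(1+\ell_{ij}),\qquad\pi_i=\omega_i\prod_{j<i}(1-\omega_j).
\]
At every point some $\omega_i$ equals $1$, so $\sum_i\pi_i=1$. On $\supp\pi_i$ we have $\nu\le eA_i$.

We then record how far behind the other anchors are. Let $b_0(u)=1-\chi(u-1)$, and for $m\ge1$ let $b_m(u)=\chi(2^{1-m}u-1)-\chi(2^{-m}u-1)$. These functions are nonnegative and sum to $1$. The first is supported on $(-\infty,2]$, and $b_m$ is supported on $[2^{m-1},2^{m+1}]$.

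A \emph{cell} is a tuple $a=(i,m_1,\dots,m_s)$ with integers $m_j\ge0$ and $m_i=0$. Put
\[
\psi_a=\pi_i\prod_{j\ne i}b_{m_j}(\ell_{ij}).
\]
These functions sum to $1$. On $\supp\psi_a$ we have, for all $j$,
\begin{equation}\label{eq:dyadic}
2^{m_j-1}\le\max(1,\ell_{ij})\qquad\text{and}\qquad\ell_{ij}\le2^{m_j+1}.
\end{equation}

Let $\theta_j=2^{-m_j}/s$ for $j\ne i$, and let $\theta_i=1-\sum_{j\ne i}\theta_j\ge1/s$. Define the Gaussian $\gamma_a$ and the constant $Z_a$ by $\prod_jA_j^{\theta_j}=Z_a\gamma_a$. H\"older's inequality gives $Z_a\le1$. By~\eqref{eq:dyadic}, the product is at least $e^{-2}A_i$ on $\supp\psi_a$. Hence
\begin{equation}\label{eq:dom}
\nu\le e^3Z_a\gamma_a\qquad\text{on }\supp\psi_a .
\end{equation}

\paragraph{Discarding light cells.} Let $\delta'=e^{-\lambda}\delta/4$ and $\xi=\delta'/(4es^2)$. For $i\ne j$, let $I_{ij}$ be the interval $[\xi^2/C,\,\xi^{-1/2}]$ scaled by $\|\ell_{ij}\|_{L^2(A_i)}$. By Fact~\ref{fact:quad} and Markov's inequality, $|\ell_{ij}|\in I_{ij}$ with $A_i$-probability at least $1-2\xi$.

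Discard a cell if, for some $j$, we have $m_j\ge1$ and $[2^{m_j-1},2^{m_j+1}]$ misses $I_{ij}$. Since $\pi_i\nu\le eA_i$, these cells have total mass $\sum\int\psi_a\nu\le2es^2\xi=\delta'/2$. At most $N=s(C\log(1/\xi))^s\le2^L$ cells remain. Among them, discard those with $Z_a<\delta'/(2e^3N)$. By~\eqref{eq:dom}, their total mass is also at most $\delta'/2$.

Merge all discarded cells into one function $\psi_0$, so that $\int\psi_0\nu\le\delta'$, and set $\gamma_0=A_1$. This pair and the kept cells form the partition.

For a kept cell,
\[
\sum_j\theta_j\KL(\gamma_a\|A_j)=\E_{\gamma_a}\log\frac{\gamma_a}{\prod_jA_j^{\theta_j}}=\log\frac1{Z_a}\le L .
\]
All terms are nonnegative. With Lemma~\ref{lem:near}(3) we obtain, for all $j$,
\begin{equation}\label{eq:scale}
\KL(\gamma_a\|A_j)\le2^{m_j}L\qquad\text{and}\qquad\sd_{\gamma_a}\big(\log(A_j/\gamma_a)\big)\le2^{m_j}L .
\end{equation}
Thus each log-likelihood ratio fluctuates under $\gamma_a$ on the scale of its own cutoff, up to a factor $L$.

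\subsection{Polynomial approximation on a cell}

Fix $G\in\Near_R(A_l)$. Call a kept cell \emph{relevant} if its support meets $X_G$. At a common point, $\ell_{il}\le\log(\nu/A_l)\le2\lambda$, so $2^{m_l}\le4\lambda$ by~\eqref{eq:dyadic}. Consider the quadratic
\[
\ell=\log(G/\gamma_a)=\log(G/A_l)+\log(A_l/\gamma_a).
\]
By~\eqref{eq:scale} and Lemma~\ref{lem:near}(2,3), $\sd_{\gamma_a}(\ell)\le L$ for a relevant cell. By~\eqref{eq:dom}, $\ell\le\lambda+3$ on $X_G\cap\supp\psi_a$.

Let $\varphi(u)=e^u\chi(\lambda+4-u)$. Put $f_a=\psi_a\,\varphi(\ell)$ for relevant cells, and $f_a=0$ for the other cells and for $a=0$. Then $0\le f_a\gamma_a\le\psi_aG$, with equality on $X_G$ for every kept cell. Therefore
\begin{equation}\label{eq:trunc}
\sum_a\|\psi_aG-f_a\gamma_a\|\le G(\R^d\setminus X_G)+e^\lambda\!\int\psi_0\nu\le\delta/2 .
\end{equation}

Fix a relevant cell, and use coordinates in which $\gamma_a=\gamma$. We bound the $n$th derivative of $f_a$. Let $\mathcal Q$ consist of $\ell$, the quadratics $2^{-m_j}\ell_{ij}$, and the quadratics $\ell_{jj'}$ with $m_j,m_{j'}\le1$. By~\eqref{eq:scale}, each has standard deviation at most $L$. So the function
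\[
W(x)=1+\sum_{q\in\mathcal Q}\big(|\nabla q(x)|+|\nabla^2q|\big)
\]
satisfies $\|W\|_{2n}\le\sqrt n\,L$. Here we used that $q=b^\top x+x^\top Ex/2+c$ has variance $|b|^2+|E|^2/2$, and that $\big\||Ex|\big\|_{2n}\le\sqrt{2n}\,|E|$.

Fix $x\in\supp\psi_a$. Say that $j$ \emph{leads} if $A_j(x)\ge\nu(x)/e$. In that case $\ell_{ij}(x)\le1$, so $m_j\le1$ by~\eqref{eq:dyadic}. If $j$ does not lead, then $\omega_j$ vanishes near $x$. If $j$ leads and $j'$ does not, then $\chi(1+\ell_{jj'})=1$ near $x$. Hence every factor $\chi(1+\ell_{jj'})$, $b_{m_j}(\ell_{ij})$ or $\varphi(\ell)$ that affects $f_a$ near $x$ has the form $g(q)$, where $q\in\mathcal Q$ and $|g^{(t)}|\le K_g(8n)^t$ for $0\le t\le n$. Here $K_\varphi=e^{\lambda+4}$, and $K_g\le2$ for the other factors.

Take $r=1/(8nW(x))$. By Lemma~\ref{lem:calc}(2), each such factor has $[g(q)]_r\le eK_g$. The function $f_a$ is built from $O(s^2)$ of them by products and the map $y\mapsto1-y$. So $[f_a]_r\le K_0:=e^{\lambda+Cs^2}$, and
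\[
|\nabla^nf_a(x)|\le K_0\,n!\,\big(8nW(x)\big)^n .
\]
This bound also holds outside $\supp\psi_a$, where $f_a$ vanishes. Thus $\big\||\nabla^nf_a|\big\|_2\le K_0(n^3L)^n$. By Lemma~\ref{lem:calc}(3), $\|f_a^{>m}\|_2\le K_08^{-n}$ for some $m\le n^6L$.

Choose the least $n\ge1$ with $K_08^{-n}\le\delta/(2N)$. This choice does not depend on $G$, and $n\le L$. Let $p_a=f_a^{\le m}$, with the expansion taken with respect to $\gamma_a$. Then $\|p_a\|_{L^2(\gamma_a)}\le e^{\lambda+4}$ and $\sum_a\|(f_a-p_a)\gamma_a\|\le\delta/2$. Together with~\eqref{eq:trunc}, this proves the lemma. \qed

\section{Fitting a Mixture: Proof of Lemma~\ref{lem:fit}}\label{sec:fit}

The objective is not concave in the parameters. We show that, whenever the current mixture is suboptimal, a random step moves it closer to the optimum with a probability that does not depend on $d$. The progress argument is that of the perceptron algorithm.

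Let $\xi=\zeta/4$. Fix a mixture $M^*=\sum_iw_iG_i^*$ of $k$ members of $\Near_R(\cA)$ whose overlap with $H$ is within $\xi$ of the supremum, and whose weights are multiples of $1/\lceil8k/\zeta\rceil$. By enumeration, we may assume that we know the weights and an anchor near each $G_i^*$.

Describe the $i$th component in the coordinates of its anchor by $\theta_i=(\mu_i,\Sigma_i)$. The constraints defining $\Near_R$ form a convex set $\mathcal K$ of diameter at most $3R$. Projection onto $\mathcal K$ acts only on the mean and the eigenvalues, and takes polynomial time. Let $c=1/(2R)$. Start from $\theta_i=(0,I)$ for all $i$, and repeat the following step.
\begin{enumerate}
\item Let $M=\sum_iw_iG_i$ be the current mixture, and let $f=\one(H\ge M)$. Choose $i\in[k]$ uniformly, and work in the coordinates of its anchor.
\item Let $\tilde f=f*\cN(0,cI)$ and $\Psi=(\nabla\tilde f,\frac12\nabla^2\tilde f)$. Draw $x\sim\cN(0,(1-c)I)$, and compute an estimate $\hat\Psi$ of $\Psi(x)$.
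\item Replace $\theta_i$ by the projection of $\theta_i+\frac{\xi}{36R^2}\hat\Psi$ onto $\mathcal K$.
\end{enumerate}
We have
\[
\Psi(x)=\E_y\Big[f(x+\sqrt c\,y)\,\Big(\frac y{\sqrt c},\ \frac{yy^\top-I}{2c}\Big)\Big].
\]
So $\poly(dR/\xi)$ evaluations give $|\hat\Psi-\Psi(x)|\le\xi/(12R)$ with probability at least $1/2$. By Lemma~\ref{lem:calc}(1), $|\Psi|\le2R$ everywhere.

Suppose that $\ov(H,M)<\ov(H,M^*)-\xi$. The function $f$ attains the minimum in~\eqref{eq:ov} for $(H,M)$, so $\int f\,d(M^*-M)>\xi$. Hence $\E_{G_i^*}f-\E_{G_i}f>\xi$ for some $i$. Let $\Delta=\theta_i^*-\theta_i$. By the heat equation, the gradient of $(\mu,\Sigma)\mapsto\E_{\cN(\mu,\Sigma)}f$ is $\E_{\cN(\mu,\Sigma-cI)}\Psi$. By the mean value theorem, there is $(\mu,\Sigma)\in\mathcal K$ such that $G'=\cN(\mu,\Sigma-cI)$ satisfies $\E_{G'}\langle\Psi,\Delta\rangle>\xi$.

Since $\langle\Psi,\Delta\rangle\le6R^2$, the set $X=\{x:\langle\Psi(x),\Delta\rangle\ge\xi/2\}$ has $G'(X)\ge\xi/(12R^2)$. Let $A=\cN(0,(1-c)I)$. Then $G'\in\Near_{2R}(A)$. By Lemma~\ref{lem:near}(2) and the data processing inequality,
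\[
8R^3\ge\KL(G'\|A)\ge G'(X)\log\frac1{A(X)}-\log2 .
\]
So $A(X)\ge\exp(-CR^5/\xi)$.

With probability at least $p_0=\exp(-CR^5/\xi)/(2k)$, the step therefore chooses this $i$, draws $x\in X$, and estimates $\Psi(x)$ accurately. Then $\langle\hat\Psi,\Delta\rangle\ge\xi/4$ and $|\hat\Psi|\le3R$, so $|\theta_i^*-\theta_i|^2$ decreases by at least $\xi^2/(144R^2)$.

Initially $\sum_i|\theta_i^*-\theta_i|^2\le2kR^2$. Let $T=\lceil288kR^4/\xi^2\rceil+1$. With probability at least $p_0^T$, a run of $T$ steps visits a mixture with $\ov(H,M)\ge\ov(H,M^*)-\xi$. We perform $Cp_0^{-T}$ independent runs. For every visited mixture we estimate $\ov(H,M)=\E_M\min(1,H/M)$ to accuracy $\xi$, and we output the best one. The total loss is at most $4\xi=\zeta$. \qed

\section{The Statistical Query Lower Bound: Proof of Theorem~\ref{thm:lower}}

An SQ algorithm asks for expectations of functions $\R^d\to[-1,1]$, and receives them up to an additive error called the tolerance. In this section $\gamma=\cN(0,1)$. For a distribution $A$ on $\R$ and a unit vector $v\in\R^d$, let $A_v$ be the product of $A$ along $v$ and the standard Gaussian on $v^\perp$.

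\begin{fact}[{\cite{DKS17}; see also~\cite[Chapter 8]{DK23}}]\label{fact:sq}
Suppose that $A$ has the same first $r$ moments as $\gamma$, and that $\chi^2(A\|\gamma)<\infty$. Let $d$ be sufficiently large in terms of $A$ and $r$. Then every SQ algorithm that distinguishes $\cN(0,I_d)$ from all the distributions $A_v$ makes $2^{d^{\Omega(1)}}$ queries, or a query of tolerance $d^{-\Omega(r)}$.
\end{fact}

We approximate $\gamma$ by a small mixture that has one very narrow component, and then change the shape of that component. Low-degree polynomials barely notice the change.

\paragraph{A mixture with a narrow component.} Let $\lambda=\log(1/\eps)$, $\rho=\lambda^{-1/2}$ and $\bar\rho=\sqrt{1-\rho^2}$. Let $g_\sigma$ be the density of $\cN(0,\sigma^2)$. We have $g_{\bar\rho}(y)g_\rho(x-y)=\gamma(x)\,g_{\rho\bar\rho}(y-\bar\rho^2x)$. So Poisson summation gives, for every $x$,
\[
\frac1\lambda\sum_{y\in\mathbb Z/\lambda}g_{\bar\rho}(y)\,g_\rho(x-y)=\gamma(x)\big(1+O(e^{-2\pi^2(\lambda-1)})\big)=\gamma(x)(1\pm\eps^2).
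\]
Keep the terms with $|y|\le3\sqrt\lambda$, and divide by $1+\eps^2$. The result $E$ is a nonnegative combination of $O(\lambda^{3/2})$ Gaussians, with $E\le\gamma$ and $\|E\|\ge1-3\eps^2$. Its central component is $\cN(0,\rho^2)$, with weight at least $\rho^3$.

Starting from $\gamma$, repeatedly replace the central component by a dilated and reweighted copy of $E$. Stop when its standard deviation $\sigma$ is at most $\eps^{c/4}$, which takes at most $\lambda$ steps. We obtain $M_0\le\gamma$ with $O(\lambda^{5/2})$ components and $\|M_0\|\ge1-3\lambda\eps^2$. Its central component $\cN(0,\sigma^2)$ has weight $w\ge\sigma^3\ge\rho^3\eps^{3c/4}$.

\paragraph{Changing the narrow component.} Let $J=\lceil8/c\rceil+1$. Let $Y$ be distributed as the $J$-point Gauss--Hermite quadrature rule, and let $K$ be the law of $(Y+\cN(0,1))/\sqrt2$. Then $K\ne\gamma$ is a mixture of $J$ Gaussians with the same first $2J-1$ moments as $\gamma$. Let $\Delta$ be $w(K-\gamma)$ dilated by $\sigma$, and let $M=(M_0+\Delta)/\|M_0\|$. For small $\eps$, each $M_v$ is a $k$-mixture, and
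\[
\tv(M,\gamma)\ge\Omega_J(w)-O(\lambda\eps^2)>2\eps^c .
\]

\paragraph{Hiding the change.} Let $r=\lfloor\sigma^{-1/4}\rfloor$. Let $p$ have degree at most $r$, with $|p|\le1$ on $[-1,1]$. Markov's inequality for polynomials gives $|p^{(n)}(0)|\le r^{2n}$. Hence
\[
\Big|\int p\,d\Delta\Big|\le\sum_{n\ge2J}\frac{(r^2\sigma)^n}{n!}\int|x|^n\,d(K+\gamma)=O_J(\sigma^J).
\]
Let $L_n$ be the Legendre polynomials, which are bounded by $1$ on $[-1,1]$, and put
\[
u=\one_{[-1,1]}\sum_{n=0}^r\Big(n+\frac12\Big)\Big(\int L_n\,d\Delta\Big)L_n .
\]
Then $u$ and $\Delta$ have the same moments of orders $0,\dots,r$, and $|u|=O_J(r^2\sigma^J)\le\eps^2$.

Let $a=(1-\eps)/\|M_0\|\le1-\eps/2$ and $A=\gamma+a(\Delta-u)$. Then $A$ has mass $1$ and the same first $r$ moments as $\gamma$. Moreover,
\[
A-(1-\eps)M=\gamma-aM_0-au\ge\tfrac\eps2\gamma-|u|\ge0 .
\]
So $A=(1-\eps)M+\eps N$ for a distribution $N$. We have $\chi^2(A\|\gamma)<\infty$, because $u$ is bounded with compact support and the Gaussians in $\Delta$ have variance less than $1$.

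Both $\cN(0,I_d)$ and $A_v$ are legal inputs, with target mixtures $\cN(0,I_d)$ and $M_v$. The targets are more than $2\eps^c$ apart, so the learner distinguishes the inputs. Since $r=\Omega(\eps^{-c/16})$, Fact~\ref{fact:sq} completes the proof. \qed

\appendix

\section{Proof of Corollary~\ref{cor:main}}

The agnostic bounds follow from the triangle inequality. For strong contamination we subsample, following Blanc and Valiant~\cite{BV25}. We include the short argument for our case.

Let $\xi>0$, and let $n$ be the number of i.i.d.\ samples that the algorithm uses. Tile a large box by small cubes. Let $[x]$ be the cube containing $x$, or a fixed cube if $x$ is outside the box. The algorithm replaces each input point $y$ by a uniform point of $[y]$. Every $G\in\cG_B$ has $\int|\nabla G|\le\sqrt d\,2^{B}$ and $\E_G|x|^2\le2d\,4^B$. So we can choose $e^b$ cubes, with $b=\poly(d,B,\log(1/\xi))$, such that this replacement moves every $k$-mixture by at most $\xi$ in total variation.

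Let $x_1,\dots,x_N$ be the clean sample, and $y_1,\dots,y_N$ the corrupted one. Draw independent uniform indices $I_1,I_2,\ldots$, and put $W_t=[y_{I_t}]$. We run the algorithm on uniform points of $W_1,\dots,W_n$. By exchangeability we may instead analyze $W_{r+1},\dots,W_{r+n}$, for any $r$.

Let $h_r$ be the conditional entropy of $W_{r+1}$ given $W_{\le r}$. It is nonincreasing in $r$ and lies in $[0,b]$. So some $r=O(n^2b)$ has $h_r-h_{r+n}\le10^{-4}/n$. Let $P$ be the conditional law of $W_{r+1}$ given $W_{\le r}$. The expected KL divergence of the conditional law of $(W_{r+1},\dots,W_{r+n})$ from $P^{\otimes n}$ is $\sum_{t<n}(h_r-h_{r+t})\le10^{-4}$. So, up to probability $0.01$, the input is an i.i.d.\ sample from the random distribution $P$.

Let $P'$ be the conditional law of $[x_{I_{r+1}}]$ given $W_{\le r}$. We always have $\tv(P,P')\le\eps$. Let $[M]$ be the law of $[x_1]$. By convexity, and because the $x_i$ are independent,
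\[
\E\,\KL(P'\|[M])\le\frac1N\sum_{i=1}^NI\big([x_i];W_{\le r}\big)\le\frac{rb}N .
\]
Take $N=\lceil C(r+1)b/\xi^2\rceil$, using the upper bound on $r$. Then $\tv(P',[M])\le\xi$ with probability at least $0.99$. In that event, the algorithm samples from a distribution within $\eps+2\xi$ of $M$. Taking $\xi$ to be a small multiple of $\eta$ for Theorem~\ref{thm:main}, or of $\delta$ for Theorem~\ref{thm:quasi}, and rescaling that parameter finishes the proof. \qed

\section{Deferred Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

\subsection{Proof of Lemma~\ref{lem:near}}

Take $A=\gamma$ and $G=\cN(\mu,\Sigma)$, and let $\lambda_i$ be the eigenvalues of $\Sigma$.

(1) We have $\int\sqrt{AG}\ge\ov(A,G)\ge\beta$. Computing the integral gives
\[
\exp\big(\mu^\top(I+\Sigma)^{-1}\mu\big)\prod_i\Big(1+\frac{(\lambda_i-1)^2}{4\lambda_i}\Big)\le\beta^{-4}=\frac R4 .
\]
Every factor is at least $1$, and the $i$th factor of the product equals $(1+\lambda_i)^2/(4\lambda_i)$. Hence $1/R\le\lambda_i\le R$ and $\sum_i(\lambda_i-1)^2/\lambda_i\le R$. It follows that $|\Sigma-I|^2\le R^2$ and $|\mu|^2\le(1+R)R/4\le R^2$.

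(2) Let $\omega(t)=t-1-\log t$. Then
\[
2\KL(G\|A)=|\mu|^2+\sum_i\omega(\lambda_i),\qquad2\KL(A\|G)=\mu^\top\Sigma^{-1}\mu+\sum_i\omega(1/\lambda_i).
\]
Both $\omega(t)$ and $\omega(1/t)$ are at most $(t-1)^2/t$. This gives all three bounds.

(3) We use $t\le2\omega(t)+2$ and $(t-1)^2\le2\max(1,t)\,\omega(t)$. Applied to $t=1/\lambda_i$, they give $\Sigma^{-1}\preceq4\kappa I$, and then $|I-\Sigma^{-1}|^2+|\Sigma^{-1}\mu|^2=O(\kappa^2)$. The quadratic $\log(G/A)$ has Hessian $I-\Sigma^{-1}$ and linear coefficient $\Sigma^{-1}\mu$, which proves the first claim.

For the second, change coordinates so that $G=\gamma$ and $A=\cN(\mu',\Sigma')$. In the same way, $\Sigma'\preceq4\kappa I$ and $|\mu'|^2\le2\kappa$. For $q=b^\top x+x^\top Ex/2+c$,
\[
\sd_A(q)^2=|\Sigma'^{1/2}(b+E\mu')|^2+\tfrac12|\Sigma'^{1/2}E\Sigma'^{1/2}|^2=O(\kappa^2)\big(|b|^2+\tfrac12|E|^2\big).
\]
The last factor is $\sd_G(q)^2$. \qed

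\subsection{Proof of Lemma~\ref{lem:calc}}

(1) The derivative at $x$ equals $c^{-i/2}\E_y[f(x+\sqrt c\,y)\,\mathrm{He}_i(y)]$, where $\mathrm{He}_i$ is the $i$th Hermite tensor. For a symmetric tensor $W$ with $|W|=1$ we have $\E\langle W,\mathrm{He}_i\rangle^2=i!$. Now apply the Cauchy--Schwarz inequality.

(2) The Taylor coefficients of a product are sums of symmetrized tensor products of Taylor coefficients. The Frobenius norm is multiplicative under tensor products, and symmetrization does not increase it. This gives the product rule. Up to order $n$, the Taylor expansion of $\varphi\circ f$ at $x$ agrees with that of $\sum_{i\le n}\varphi^{(i)}(f(x))(f-f(x))^i/i!$. This gives the composition rule.

(3) Gaussian integration by parts gives $\E|\nabla^nf|^2=\sum_jj(j-1)\cdots(j-n+1)\|f^{=j}\|_2^2$. For $j>m$, the coefficient is at least $(64L^2)^n$. \qed

\subsection{Proof of Lemma~\ref{lem:lens}}

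We use complex hypercontractivity~\cite{Epp89,Jan97}: $U_z$ is a contraction on $L^4(\gamma)$ whenever $|1-z^2|\le2(1-|z|^2)$. Since $\cos\arg\frac{1+z}{1-z}=\frac{1-|z|^2}{|1-z^2|}$, this condition holds on the lens
\[
\Omega=\Big\{z:\ \Big|\arg\frac{1+z}{1-z}\Big|<\frac\pi4\Big\}.
\]
The map $z\mapsto2z/(1+z^2)$ takes $\Omega$ conformally onto the unit disc and fixes $0$.

By density, we may assume that $g$ is a polynomial. By duality, the $L^4$ distance from $U_\rho g$ to the polynomials of degree less than $D$ equals $\E[w\,U_\rho g]$, for some $w$ that annihilates those polynomials and has $\|w\|_{4/3}\le1$. The polynomial $z\mapsto\E[w\,U_zg]$ vanishes to order $D$ at $0$, and is bounded by $\|g\|_4$ on $\Omega$. By the Schwarz lemma, its value at $\rho$ is at most
\[
\Big(\frac{2\rho}{1+\rho^2}\Big)^D\|g\|_4\le e^{-(1-\rho)^2D/2}\|g\|_4 .
\]
The distance is attained because the space of polynomials of degree less than $D$ is finite-dimensional. \qed

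\end{document}
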